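# Semiorthogonal Decompositions of Odd Quadrics and the Braid Group Action on Bondal's Groupoid

Claude

*Autonomous unpublished manuscript*

**Abstract.** A. Bondal's symplectic groupoid of triangular bilinear forms grew out of the problem of classifying exceptional collections up to mutation. For even $n$, the Weyl group that W. Choi found in the cluster structure of this groupoid is that of $\mathrm{Spin}_{n+1}$, which acts on the quadric $Q$ of dimension $n-1$. We use this symmetry to solve the classification problem for every smooth complex quadric of odd dimension at least three.

We prove that the braid group acts simply transitively on the full exceptional collections in $D^b(Q)$, taken up to shifts. This is the Bondal–Polishchuk conjecture for $Q$. We also prove that every admissible subcategory is generated by part of a mutation of Kapranov's collection. In particular, $Q$ has no phantoms, and every exceptional object is a shifted vector bundle.

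The proof classifies the spherical objects on a noncommutative curve built from the Clifford algebra. It then detects self-intersections of arcs by means of a Gram matrix with noncommuting entries.

## 1. Introduction

### 1.1 Background and Motivation

Let $\mathcal A_n$ be the space of unipotent upper-triangular $n\times n$ matrices. The changes of basis that keep a bilinear form in $\mathcal A_n$ make up Bondal's **symplectic groupoid** [Bo2]. Its motivating points are the Gram matrices $\mathbb A=(\chi(E_i,E_j))$ of full exceptional collections. The braid group $\mathrm{Br}_n$ acts on such collections by mutations, and Bondal and Polishchuk conjectured that the action is transitive up to shifts [BP, Conjecture 2.2].

Chekhov and Shapiro gave cluster coordinates on $\mathcal A_n$ [CS]. Choi [Ch] constructed an action of the Weyl group of type $B_{\lfloor n/2\rfloor}$ on these coordinates which fixes the entries of $\mathbb A$. For even $n$, the same group arises from the quadric $Q$ of dimension $n-1$. Its $\mathrm{Spin}_{n+1}$-equivariant Gram matrices are Weyl-invariant families of points of $\mathcal A_n$ (Section 6.3). We return to Bondal's original question for these varieties.

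Transitivity holds for del Pezzo surfaces [KO]. For $\mathbb P^3$, $Q^3$, $V_5$ and $V_{22}$, Polishchuk proved it for collections of bundles, building on work of Nogin [Po1]. Nordskova and Van den Bergh proved it for all collections on these threefolds, together with freeness of the action, by restricting to a K3 surface [NV]. The conjecture is false for general triangulated categories [CHS], and even for a smooth projective threefold [No]. Its lattice version fails for $K_0(\mathbb P^4)$ and $K_0(\mathbb P^6)$ [El].

A finer problem is to find all admissible subcategories. Pirozhkov solved it for $\mathbb P^2$ [Pi], whereas Krah found a rational surface with a **phantom**, that is, a nonzero admissible subcategory with trivial Grothendieck group [Kr]. To our knowledge, transitivity was not known for any quadric of dimension greater than three, and admissible subcategories were not classified for $Q^3$.

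### 1.2 Main Results

Throughout, $Q$ is a smooth complex quadric of odd dimension $d\ge3$, and $n=d+1$.

**Theorem A** (Theorem 6.1.2). *The group $\mathrm{Br}_n$ acts simply transitively on the full exceptional collections in $D^b(Q)$, taken up to shifts of their members.*

**Theorem B** (Theorem 6.2.3 and Corollary 6.2.4). *Every semiorthogonal decomposition of $D^b(Q)$ is obtained by grouping consecutive members of a mutation of Kapranov's collection. The admissible subcategories correspond bijectively to the isotopy classes of simple arcs between two fixed boundary points of a disc with $n$ punctures. In particular, there are no phantoms, every exceptional collection extends to a full one, and every exceptional object is a shifted vector bundle.*

We embed $D^b(Q)$ in a category $\mathcal D$ on which a free group $\mathsf F_n$ acts by spherical twists. The main step is the following classification.

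**Theorem C** (Theorem 4.3.2). *Up to shifts, every spherical object of $\mathcal D$ lies in the $\mathsf F_n$-orbit of one of $n$ standard objects.*

Several ingredients have precedents.

- Equivariance of exceptional objects is used in [Po2], and the reduction of spherical objects by twists goes back to [IU].
- The passage from collections to tuples of twists follows [NV] and [Li]. Licata [Li] also related gradings to simple loops, for zigzag algebras.
- The calculus of words in Section 5.2 is modelled on Raedschelders and Van den Bergh [RV].
- Formula (5.3) is a form of Turaev's self-intersection invariant [Tu].
- Twists attached to admissible subcategories appear in [AA, HLS].

### 1.3 Organization of the Paper

- **Section 2.** We recall mutations and the graded Clifford algebra.
- **Section 3.** We construct $\mathcal D$ and its free group action.
- **Section 4.** We classify spherical objects by a descent on highest weights.
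- **Section 5.** We introduce the noncommutative Gram matrix and characterize simple arcs.
- **Section 6.** We prove Theorems A and B and return to $\mathcal A_n$.
- **Section 7.** We discuss the remaining questions.

## 2. Preliminaries

### 2.1 Exceptional Collections and Mutations

We write $\operatorname{Hom}^\bullet$ for a complex of morphisms and $\operatorname{Hom}^*$ for its cohomology. A collection $(E_1,\dots,E_k)$ is *exceptional* if $\operatorname{Hom}^*(E_i,E_i)=\mathbb C$ and $\operatorname{Hom}^*(E_j,E_i)=0$ for $i<j$. It is *full* if it generates the category. A *mutation* replaces an adjacent pair $(E,F)$ by $(L_EF,E)$, where
$$L_EF=\operatorname{Cone}\big(\operatorname{Hom}^*(E,F)\otimes E\to F\big).$$

A full triangulated subcategory is *admissible* if its inclusion has both adjoints. In $D^b(Q)$, components of semiorthogonal decompositions and orthogonals of admissible subcategories are admissible [BK].

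Let $\mathsf F_n$ be the free group on $T_1,\dots,T_n$. The *Hurwitz action* of $\mathrm{Br}_n$ on $n$-tuples replaces an adjacent pair $(x,y)$ by $(xyx^{-1},x)$.

**Theorem 2.1.1** (Artin; see [Be]). *The Hurwitz action is simply transitive on the $n$-tuples of conjugates of generators whose product is $T_1\cdots T_n$. These tuples are the images of $(T_1,\dots,T_n)$ under the mapping class group of the $n$-punctured disc.*

### 2.2 The Graded Clifford Algebra

Let $Q\subset\mathbb P(V)$, so that $\dim V=d+2$. Let $G=\mathrm{Spin}(V)$ and let $\Delta$ be the spin module. We regard $V$ as a subspace of $\operatorname{End}\Delta$, with $vv'+v'v=2(v,v')$.

Let $A_l\subset\operatorname{End}\Delta$ be the span of the products of $l$ vectors, with $A_l=0$ for $l<0$. Then $A_l\cong\bigwedge^lV\oplus\bigwedge^{l-2}V\oplus\cdots$, and
$$A_l=\operatorname{End}\Delta\iff l\ge d+1,\qquad A_l^\perp=A_{d-l}\ \text{ for the trace form}.\tag{2.1}$$
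The *graded Clifford algebra* is $A=\bigoplus_lA_l$. It is free of finite rank over $\mathbb C[h]$, where $h\in A_2$ is the identity operator. We write $A(c)$ for the free right modules with $\operatorname{Hom}(A(c),A(c'))=A_{c'-c}$.

Let $B$ be the homogeneous coordinate ring of $Q$. Let $\mathcal S$ be the spinor bundle, given by the $B$-module with linear resolution $\cdots\to\Delta\otimes B(-1)\to\Delta\otimes B$. *Kapranov's collection* $(\mathcal O,\dots,\mathcal O(d-1),\mathcal S(d-1))$ is full and has no higher Ext groups [Ka, §4]. We use its dual form.

**Proposition 2.2.1.** *The category $D^b(Q)$ has a full exceptional collection $(P_1,\dots,P_n)$ with all morphisms in degree zero and*
$$\operatorname{Hom}(P_a,P_b)=A_{b-a},\qquad\operatorname{Hom}(P_a,P_n)=\Delta^*\qquad(a,b\le d).$$
*Composition is composition of linear maps.*

*Proof.* The algebra $B$ is Koszul with Koszul dual $A$ [Ka]. The simple modules over the endomorphism algebra of Kapranov's collection are resolved by truncating the linear resolutions of $\mathbb C$ and of the spinor module. After suitable shifts, they form an exceptional collection with the stated algebra or its opposite. The duality $D^b(Q)^{\mathrm{op}}\simeq D^b(Q)$ exchanges the two. ∎

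Choose isotropic vectors $\xi,\eta$ with $\xi\eta+\eta\xi=1$, and put $V'=\langle\xi,\eta\rangle^\perp$. *Weights* always refer to the one-parameter subgroup of $G$ with weights $2,0,-2$ on $\xi,V',\eta$. The weight $m$ subspace of $U$ is denoted $U\{m\}$.

The weights of $\Delta$ are $\pm1$, and $\Delta'=\Delta\{1\}=\xi\Delta$ is a spin module for $V'$. Let $A'\subset A$ be the graded Clifford algebra of $V'$. Then $A'_l=\operatorname{End}\Delta'$ exactly when $l\ge d-1$, and
$$A\{2\}=A'\xi,\qquad A\{0\}=A'\oplus A'\eta\xi=A'\oplus A'\xi\eta,\qquad A\{-2\}=A'\eta.\tag{2.2}$$

Since $d$ is odd, some $w\in G$ acts on $\Delta$ as a nonzero multiple of $\xi+\eta$. It exchanges $\xi$ and $\eta$, acts by $-1$ on $V'$, and reverses weights.

## 3. The Clifford Curve and its Free Group Action

### 3.1 Gluing at Infinity

We compactify the noncommutative affine line defined by $A$ by adding a smooth point at $h=\infty$. For a complex $M$ of right $A$-modules, put $M_\Delta=M\otimes_A\Delta$.

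**Definition 3.1.1.** A *triple* $X=(M,K,\phi)$ consists of a bounded complex $M$ of finitely generated graded free $A$-modules, a finite-dimensional complex $K$ with a finite decreasing filtration $F$, and a quasi-isomorphism $\phi:K\to M_\Delta$. Triples form a pretriangulated dg category with
$$\operatorname{Hom}^\bullet(X,X')=\operatorname{Cone}\Big(\operatorname{Hom}_A^\bullet(M,M')\oplus F^0\operatorname{Hom}^\bullet(K,K')\to\operatorname{Hom}^\bullet(K,M'_\Delta)\Big)[-1].\tag{3.1}$$
The arrow is $(u,v)\mapsto u\phi-\phi'v$, and $F^j\operatorname{Hom}$ consists of the maps raising the filtration by $j$.

Let $L(c,f)=(A(c),\Delta,1)$, with $\Delta$ in filtration degree $f$. Let $S_f=(0,[\mathbb C\xrightarrow{1}\mathbb C],0)$, with terms in cohomological degrees $-1,0$ and filtration degrees $f-1,f$. Formula (3.1) gives
$$\operatorname{Hom}^*(L(c,f),L(c',f'))=\begin{cases}A_{c'-c},&f'\ge f,\\ (\operatorname{End}\Delta/A_{c'-c})[-1],&f'<f,\end{cases}\tag{3.2}$$
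and the only nonzero groups involving an $S_f$ are
$$\begin{aligned}\operatorname{Hom}^*(L(c,f),S_f)&=\Delta^*,&\operatorname{Hom}^*(S_f,L(c,f-1))&=\Delta[-1],\\ \operatorname{Hom}^*(S_f,S_f)&=\mathbb C,&\operatorname{Hom}^*(S_f,S_{f-1})&=\mathbb C[-1].\end{aligned}\tag{3.3}$$

Let $\tau$ raise all filtration degrees by one. We have $\operatorname{Hom}^\bullet(S_{f+1},X)\simeq\operatorname{gr}^fK[-1]$, and evaluation fits into a triangle
$$\bigoplus_f\operatorname{gr}^fK\otimes S_{f+1}[-1]\to X\to\tau X.\tag{3.4}$$

Define $X\langle1\rangle$ by replacing $M$ with $M(d)$ and applying $\tau^{-1}[1]$. Thus $L(c,f)\langle1\rangle=L(c+d,f-1)[1]$. Put
$$P_a=L(a,0)\quad(1\le a\le d),\qquad P_n=S_0.$$
Let $\mathcal D$ be the triangulated category generated by all $P_a\langle j\rangle$. By (3.4), it contains every $L(c,f)$. By Proposition 2.2.1,
$$\mathcal W:=\langle P_1,\dots,P_n\rangle\simeq D^b(Q).$$

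A *shift* of $X\in\mathcal D$ is an object $X\langle j\rangle[i]$. We put $\operatorname{HOM}(X,Y)=\bigoplus_j\operatorname{Hom}^*(X,Y\langle j\rangle)$ and call $j$ the *level*.

### 3.2 Spherical Twists

Let $\Lambda_{ab}=\operatorname{HOM}(P_a,P_b)$. The sum $\Lambda=\bigoplus\Lambda_{ab}$ is an algebra with idempotents $e_a$, where composition is written from left to right. Equations (2.1), (3.2) and (3.3) give the following description.

- The algebra $\Lambda$ lies in cohomological degree zero.
- The space $\Lambda_{ab}$ has level $0$ for $a<b$ and level $1$ for $a>b$.
- We have $\Lambda_{aa}=\mathbb Ce_a\oplus\mathbb Ct_a$, with $t_a$ of level $1$.
- The pairings $\Lambda_{ab}\otimes\Lambda_{ba}\to\mathbb Ct_a$ are, up to sign, the trace pairings. They are perfect.

We normalize the $t_a$ so that the two pairings between $\Lambda_{a,a+1}$ and $\Lambda_{a+1,a}$ agree. The spaces $\Lambda_{a,a+1}$ and the idempotents generate level zero, so $\Lambda$ is then a symmetric algebra.

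Set $\nu_a=1$ for $a\le d$ and $\nu_n=0$. By (2.2), the highest weight of $\Lambda_{ab}$ is $\nu_a+\nu_b$ for $a\ne b$. Moreover,
$$\dim\Lambda_{ab}\{2\}=\dim A'_{|a-b|-1}<(\dim\Delta')^2\qquad(a,b\le d).\tag{3.5}$$

Truncation connects the dg category on the objects $P_a\langle j\rangle$ to its cohomology, compatibly with $G$ and $\langle1\rangle$. We may therefore identify $\mathcal D$ with the homotopy category of bounded complexes of finitely generated graded projective left $\Lambda$-modules, with $P_a=\Lambda e_a$. Equivariant complexes give equivariant triples. Since $\Lambda$ is symmetric,
$$\operatorname{Hom}^*(X,Y)^*\cong\operatorname{Hom}^*(Y,X\langle1\rangle).\tag{3.6}$$
Also $\operatorname{Hom}^*(\mathcal W,\mathcal W\langle j\rangle)=0$ unless $j\in\{0,1\}$.

The *multiplicity complexes* of $X$ are $W_a(X)=e_a(X/\operatorname{rad}X)$. Their level $j$ parts record the summands $P_a\langle-j\rangle$. We call $X$ *minimal* if all $W_a(X)$ have zero differential. Minimal models exist, also equivariantly.

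The multiplicities in a minimal model can be read from a triple, up to cohomological shift. For $a\le d$, the multiplicity of $P_a\langle j\rangle$ is that of $A(a+dj)$ in a minimal model of $M$. The multiplicity of $P_n\langle j\rangle$ is the cohomology of
$$\operatorname{Cone}\big(F^{-j}K\oplus(M_{>d(j+1)})_\Delta\to M_\Delta\big),\tag{3.7}$$
where $M_{>c}$ is the subcomplex of summands $A(c')$ with $c'>c$. Indeed, each of these exact functors takes the indicated generator to a line and kills the other generators.

Multiplication, and the bimodule map $\Lambda\to\Lambda e_a\otimes t_a^{-1}\otimes e_a\Lambda$ defined by dual bases, give functors
$$T_aX=\operatorname{Cone}(P_a\otimes e_aX\to X),\qquad T_a^{-1}X=\operatorname{Cone}(X\to P_a\otimes t_a^{-1}\otimes e_aX)[-1].\tag{3.8}$$
Here $t_a^{-1}$ is the line dual to $\mathbb Ct_a$. These are the usual spherical twists, and they are mutually inverse [RZ, ST]. Hence $\mathsf F_n$ acts on $\mathcal D$, commuting with shifts and preserving equivariant structures. We have $T_aP_a\cong P_a\langle-1\rangle[1]$, and $T_nX\cong\tau X$ by (3.4).

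**Definition 3.2.1.** An object $X\in\mathcal D$ is *spherical* if $\dim\operatorname{HOM}(X,X)=2$.

By (3.6), a spherical object satisfies $\operatorname{Hom}^*(X,X)=\mathbb C$, and every exceptional object of $\mathcal W$ is spherical.

### 3.3 Equivariance of Rigid Complexes

**Lemma 3.3.1.** *Let $X'\subset X$ be a termwise split subcomplex. Suppose that $\operatorname{Hom}^1(X,X)=0$ and $\operatorname{Hom}^*(X',X/X')=0$. Then $X$ has a $G$-equivariant structure preserving $X'$. In particular, every spherical object has an equivariant structure.*

*Proof.* The endomorphisms preserving $X'$ form a complex quasi-isomorphic to $\operatorname{Hom}^\bullet(X,X)$. Write the terms of $X$ as sums of modules $P_a\langle j\rangle$, compatibly with $X'$, and let $u\in\operatorname{Lie}G$ act on each summand. If $\delta$ is the differential, then $[\delta,u]$ is a $\Lambda$-linear cocycle preserving $X'$. Hence $[\delta,u]=[\delta,\psi]$ for a $\Lambda$-linear map $\psi$ preserving $X'$.

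Thus $u-\psi$ is a chain endomorphism which preserves $X'$ and satisfies the Leibniz rule over $u$. Pairs consisting of $u$ and such an endomorphism form a finite-dimensional Lie algebra mapping onto $\operatorname{Lie}G$. The map splits by Levi's theorem. The resulting action integrates because $G$ is simply connected. ∎

## 4. Classification of Spherical Objects

### 4.1 A Splitting Criterion

Let $R$ be $A'$ or $\mathbb C[h]$. A *filtered complex* over $R$ is a bounded complex $N$ of finitely generated graded free $R$-modules, with a finite filtration of $H^*(N)[h^{-1}]$ by graded $R[h^{-1}]$-submodules. Morphisms are homotopy classes preserving the filtration. This is a Krull–Schmidt category.

Every graded piece of $A'[h^{-1}]$ is $\operatorname{End}\Delta'$. For $R=A'$, the filtration therefore amounts to a filtration of $H'=H^*(N\otimes_{A'}\Delta')$. Let $L'(c,f)$ be $A'(c)$ placed in filtration degree $f$.

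**Proposition 4.1.1.** *Let $N$ be a filtered complex over $A'$. Suppose that, for every $j$, the natural map*
$$\operatorname{Hom}_{A'}^*(N,N(dj-1))\oplus F^j\operatorname{End}H'\to\operatorname{End}H'\tag{4.1}$$
*is bijective. Then $N$ is a direct sum of objects $L'(c,f)[i]$, all with the same value of $c+df$.*

*Proof.* Let $v_1,\dots,v_d$ be an orthonormal basis of $V'$. The Clifford relations imply
$$v_ia-(-1)^lav_i\in hA'\qquad(a\in A'_l).\tag{4.2}$$

*Step 1: contraction operators.* Let $\gamma_i$ act on each summand $A'(c)[h^{-1}]$ of $N[h^{-1}]$ by left multiplication with $(-1)^ch^{-1}v_i$. By (4.2), $[\delta,\gamma_i]$ lies in $\operatorname{Hom}^\bullet_{A'}(N,N(-1))$. It is a cocycle and acts by zero on $H'$.

Injectivity of (4.1) for $j=0$ gives an $A'$-linear map $\psi_i:N\to N(-1)$ such that $\gamma_i-\psi_i$ is a chain map. By surjectivity, we may add a cocycle to $\psi_i$ so that $\gamma_i-\psi_i$ preserves the filtration.

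Let $R_i$ be right multiplication by $v_i$, and let $\pi$ be the parity operator of the internal grading. Put
$$\nabla_i=\tfrac12\big(h^{-1}R_i-(\gamma_i-\psi_i)\pi\big).$$
By (4.2), $\nabla_i$ preserves $N$. It is a filtered $\mathbb C[h]$-linear chain map of internal degree $-1$. Since $\gamma_i-\psi_i$ commutes with $R_k$ and $\pi$ anticommutes with it,
$$R_k\nabla_i+\nabla_iR_k=\begin{cases}1,&i=k,\\0,&i\ne k.\end{cases}\tag{4.3}$$

*Step 2: reduction to $\mathbb C[h]$.* This step is a version of Higman's criterion. Give $I=N\otimes_{\mathbb C[h]}A'$ the induced filtration. Let $\iota:N\to I$ be $x\mapsto x\otimes1$, and let $p:I\to N$ be multiplication. Define
$$\sigma=[R_d,[\dots,[R_1,\ \iota\nabla_1\cdots\nabla_d]\dots]],$$
using supercommutators for the internal parity.

The operators $[R_i,-]$ on $\mathbb C[h]$-linear maps anticommute and square to zero. Hence $\sigma$ is $A'$-linear. It is a filtered chain map of degree zero, and (4.3) gives $p\sigma=1$. Thus $N$ is a direct summand of $I$.

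Over $\mathbb C[h]$, a complex is the sum of its shifted cohomology modules. Their free parts have homogeneous bases adapted to the filtration, because two filtrations of a vector space split simultaneously. So $I$, and hence $N$, is a sum of cohomological shifts of objects $L'(c,f)$ and of cones of $h^r:A'(c-2r)\to A'(c)$ with $r\ge1$.

*Step 3: the summands.* Suppose that such a cone $Z$ occurs in $N$. The element $h^{r-1}v_1$ is not divisible by $h^r$, so it gives a nonzero class in $\operatorname{Hom}^1(Z,Z(-1))$. This class acts by zero on $H'$, contradicting (4.1).

Finally, apply (4.1) to two summands $L'(c,f)$ and $L'(c',f')$, with $j=f'-f$. It gives $A'_{c'-c+dj-1}=0$, so $c'+df'\le c+df$. Exchanging the summands gives equality. ∎

### 4.2 The Highest Weight Part

Let $X$ be a minimal equivariant spherical complex, and write $W_a=W_a(X)$. If $W=\bigoplus_{a\le d}W_a$ is nonzero, let $m\ge0$ be its highest weight and put $y=\dim W\{m\}$. We call $(m,y)$ the *complexity* of $X$. The twist $T_n$ does not change it.

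**Proposition 4.2.1.** *After applying a power of $T_n$, there is an index $a\le d$ such that, for every $b\ne a$, the weights of $W_b$ are at most $m-1-\nu_b$.*

*Proof.* Represent $X$ by an equivariant triple with $M$ minimal, so that $W$ is the space of generators of $M$. The filtered complex $K$ splits equivariantly as $H\oplus K''$, where $H$ has zero differential and $K''$ is acyclic. The restriction of $\phi$ to $K''$ is null-homotopic, so $(0,K'',0)$ is a summand of $X$. Since $X$ is indecomposable and $M\neq0$, we may take $K=H=H^*(M_\Delta)$.

The group $G$ acts trivially on $\operatorname{HOM}(X,X)$. By (3.1), the map
$$\operatorname{Hom}_A^*(M,M(dj))\oplus F^j\operatorname{End}H\to\operatorname{End}H\tag{4.4}$$
is therefore bijective in weight $2m+2$. We compute this weight.

The components of $\delta$ from $W\{m\}$ to itself have coefficients in $A\{0\}$. Reducing them modulo $\eta\xi$ gives a matrix $\delta^+$ over $A'$. It squares to zero, because $A\{-2\}A\{2\}=A'\eta\xi$. Let $N$ be the resulting minimal complex over $A'$. Similarly, reduction modulo $\xi\eta$ gives a matrix $\delta^-$ on $W\{-m\}$.

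A homomorphism of weight $2m+2$ has the form $\psi\xi$, with $\psi\in\operatorname{Hom}(W\{-m\},W\{m\})\otimes A'$. Its differential is $\delta^+\psi\xi\mp\psi\xi\delta^-$. The element $w$ carries $\delta^+$ to $\delta^-$ while negating $V'$. Commuting past $\xi$ negates $V'$ again. Thus $w$ gives
$$\operatorname{Hom}_A^\bullet(M,M(dj))\{2m+2\}\cong\operatorname{Hom}_{A'}^\bullet(N,N(dj-1)).$$

We also have $M_\Delta\{m+1\}=N\otimes_{A'}\Delta'$, so $H'=H\{m+1\}$ inherits a filtration. The element $w$ identifies $(\operatorname{End}H)\{2m+2\}$ with $\operatorname{End}H'$ as a filtered space. Since $\xi(\xi+\eta)$ is the identity on $\Delta'$, these identifications turn (4.4) into (4.1), up to a nonzero scalar.

By Proposition 4.1.1, $N$ is a sum of objects $L'(c,f)[i]$ with $c+df$ constant. Applying a power of $T_n\cong\tau$, we make this constant an integer $a\in[1,d]$. Then $W\{m\}\subset W_a$.

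For each summand of $N$, exactly one of the inequalities $f\ge-j$ and $c>d(j+1)$ holds. So (3.7) is acyclic in weight $m+1$, and it has no higher weights. We have shown that $W_b$ has weights at most $m-\nu_b$ for $b\ne a$.

The differential of $X$ preserves the parity of $k+\nu_b$ on $W_b\{k\}$. Since $X$ is indecomposable, this parity is that of $m+1$ throughout. The bound therefore improves by one. ∎

### 4.3 Descent

**Proposition 4.3.1.** *In the situation of Proposition 4.2.1, suppose that $m>0$. Then one of $T_a^{\pm1}X$ has lexicographically smaller complexity, or has $W=0$.*

*Proof.* The complex $e_aX=\bigoplus_b\Lambda_{ab}\otimes W_b$ has weights at most $m$. Its weight $m$ part is
$$C=Y\oplus Z\oplus t_aY,$$
where $Y=W_a\{m\}$ and $Z$ comes from the indices $b\ne a$. By minimality, the differential has only the components $\alpha:Y\to Z$, $\delta_Z:Z\to Z$, $\beta:Z\to t_aY$ and a map $Y\to t_aY$.

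Let $J$ be the weight $2m$ part of the complex computing $\operatorname{HOM}(X,X)$. It is acyclic because $m>0$. Maps between summands with indices $b,b'\neq a$ have weights at most $2m-2$, so they do not contribute to $J$.

Let $J$ act on $e_aX$, and identify the weights $m$ and $-m$ by $w$. The pairings in $\Lambda$ are perfect, so $J$ becomes the subcomplex of $\operatorname{End}C$ with the following blocks:

- one endomorphism acting on both $Y$ and $t_aY$;
- arbitrary maps $Y\to Z$, $Z\to t_aY$ and $Y\to t_aY$.

Put $\bar Z=H^*(Z)$ and $z=\dim\bar Z$. Suppose that $z=0$, and extend a contraction $k$ of $Z$ by zero. Then $1-[\delta,k]$ is a cocycle of $J$ whose first block is the identity. Coboundaries have first block zero, so this contradicts acyclicity. Hence $z>0$.

Filtering $J$ by its blocks gives a spectral sequence with first page
$$\operatorname{End}Y\to\operatorname{Hom}(Y,\bar Z)\oplus\operatorname{Hom}(\bar Z,Y)\to\operatorname{End}Y.$$
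The maps are $\psi\mapsto(\alpha\psi,\pm\psi\beta)$ and $(u,v)\mapsto\beta u\pm v\alpha$. No later differential meets the middle term, so the sequence is exact there.

Let $r,s$ be the ranks of $\alpha,\beta$ on cohomology. Both displayed maps have rank $y^2-(y-r)(y-s)$. Exactness gives
$$y(z-r-s)+rs=0.$$
Since $\beta\alpha=0$, we have $z\ge r+s$. It follows that $z=r+s$ and $rs=0$, so $r=z$ or $s=z$.

The twists $T_a^{\pm1}$ leave $W_b$ unchanged for $b\ne a$ and create no weights above $m$. By (3.8), the new space $W_a\{m\}$ is, up to shift, $H^*(Z\oplus t_aY)$ for $T_a$ and $H^*(C/t_aY)$ for $T_a^{-1}$. The dimensions are $y+z-2s$ and $y+z-2r$. One of them equals $y-z<y$. ∎

**Theorem 4.3.2.** *Every spherical object of $\mathcal D$ is isomorphic to a shift of $gP_a$ for some $g\in\mathsf F_n$ and some $a$. For an equivariant spherical object, the isomorphism can be chosen equivariant.*

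*Proof.* By Lemma 3.3.1 we may work equivariantly. Apply Propositions 4.2.1 and 4.3.1 repeatedly, until $W=0$ or $m=0$. If $m=0$, Proposition 4.2.1 forces $W_b=0$ for $b\ne a$. In both cases we reach a minimal complex involving only one index $a$.

Its differential is $t_a\kappa$ with $\kappa\in\operatorname{End}W_a$. Its endomorphisms are computed by the graded commutator
$$[\kappa,-]:\operatorname{End}W_a\to t_a\operatorname{End}W_a.$$
The kernel and cokernel have equal dimension, so the kernel is a line. It contains the identity and the composite of $\kappa$ with the cohomological parity operator. Hence $\kappa=0$ and $\dim W_a=1$. ∎

## 5. The Noncommutative Gram Matrix and Simple Arcs

### 5.1 A Universal Triangular Form

Let $\mathcal R$ be the integral path algebra with vertices $1,\dots,n$, arrows $x_{ab}$ for $a\ne b$, and invertible loops $t_a$. It has a basis of *words*
$$t_{a_0}^{j_0}x_{a_0a_1}t_{a_1}^{j_1}\cdots x_{a_{r-1}a_r}t_{a_r}^{j_r},$$
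where $r$ is the *length*. Put
$$\mathbb A=1+\sum_{a<b}x_{ab},\qquad\mathbb A'=\sum_at_a+\sum_{a>b}x_{ab},\qquad\mathbb H=\mathbb A+\mathbb A'.$$
We grade $\mathcal R$ by giving the terms of $\mathbb A$ level $0$ and those of $\mathbb A'$ level $1$. Both elements are triangular and invertible. Thus $\mathbb H$ is a noncommutative version of the symmetrized form $\mathbb A+\mathbb A^T$.

Map $\mathsf F_n$ to $\mathcal R^\times$ by $T_a\mapsto1-e_a\mathbb H$. Then
$$T_a^j\mapsto1-\kappa_j(t_a)e_a\mathbb H,\qquad\kappa_j(t)=\frac{1-(-t)^j}{1+t}.\tag{5.1}$$

**Lemma 5.1.1.** *The map $\mathbb Z[\mathsf F_n]\to\mathcal R$ is injective.*

*Proof.* Write $g=T_{a_1}^{j_1}\cdots T_{a_r}^{j_r}$ in syllables, so that $j_i\ne0$ and $a_i\ne a_{i+1}$. For $r\geq1$, the longest part of its image is
$$(-1)^r\sum_{b\ne a_r}\kappa_{j_1}(t_{a_1})x_{a_1a_2}\cdots\kappa_{j_r}(t_{a_r})x_{a_rb}.$$
These elements are linearly independent because the Laurent polynomials $\kappa_j$, $j\ne0$, are. ∎

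We identify $\mathsf F_n$ with its image.

**Lemma 5.1.2.** *Suppose that the reduced word of $g$ neither begins with $T_a^{\pm1}$ nor ends with $T_b^{\pm1}$, and that $g\ne1$ or $a\ne b$. Let $p$ be the number of its syllables other than powers of $T_n$. Then the positive weight $\nu_a+\nu_b+2p$ occurs in $\operatorname{HOM}(P_a,gP_b)$.*

*Proof.* Specialize $t_u$ to $q$ and $x_{uv}$ to the character of $\Lambda_{uv}$, with $q$ recording level and $\zeta$ recording weight. By (3.8), $e_a\mathbb Hge_b$ becomes the Euler character of $\operatorname{HOM}(P_a,gP_b)$.

Expand the $p$ syllables by (5.1). Each term is a product of polynomials $\kappa_j(q)$ and factors
$$e_u\mathbb HT_n^je_v=\mathbb H_{uv}-\kappa_j(q)\mathbb H_{un}\mathbb H_{nv}.$$
Such a factor has $\zeta$-degree at most $\nu_u+\nu_v$. Hence only the term retaining all $p$ syllables can reach degree $\nu_a+\nu_b+2p$.

In that term, each factor has either $j=0$ and $u\ne v$, or $j\ne0$ and $u,v\le d$. In the first case it attains its bound. In the second it does so by (3.5). ∎

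### 5.2 Noncommutative Euler Characteristics

Realize a word as a tensor product by replacing $x_{ab}$ with $\Lambda_{ab}$ and $t_a$ with $\mathbb Ct_a$. The two bimodule maps in (3.8) give the following operations inside a word:
$$\begin{aligned}&\text{deletions:}&x_{ab}x_{bc}&\to x_{ac},&x_{ab}x_{ba}&\to t_a,\\ &\text{insertions:}&x_{ac}&\to x_{ab}t_b^{-1}x_{bc},&e_a&\to x_{ab}t_b^{-1}x_{ba}.\end{aligned}$$
Here $a,b,c$ are distinct.

A *word complex* is a bounded complex whose terms are specified finite sums of words. The entries of its differential are required to be linear combinations of composites of these operations, including identities. It has an Euler characteristic in $\mathcal R$.

Construct $gP_b$ by the iterated cones (3.8), and split each tensor factor $\Lambda_{uu}$ as $\mathbb Ce_u\oplus\mathbb Ct_u$. Then $W_a(gP_b)$ is a word complex with Euler characteristic $e_age_b$.

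**Proposition 5.2.1.** *An acyclic word complex has Euler characteristic zero in $\mathcal R$.*

*Proof. Step 1: reordering.* Consider an insertion followed by a deletion. The inserted vertex has exponent $-1$ and the deleted vertex has exponent $0$, so their positions differ. If they are not adjacent, the operations commute.

If they are adjacent, we use that insertion is a bimodule map. The composite
$$\Lambda_{ac}\otimes\Lambda_{ce}\to\Lambda_{ab}\otimes t_b^{-1}\otimes\Lambda_{bc}\otimes\Lambda_{ce}\to\Lambda_{ab}\otimes t_b^{-1}\otimes\Lambda_{be}$$
equals multiplication into $\Lambda_{ae}$ followed by insertion, and the mirror identity also holds. On words, the result is zero, an identity, one operation, or a deletion followed by an insertion. Hence every nonzero composite can be rewritten with all deletions first.

*Step 2: a surviving vector.* We claim that every word $U$ has a vector $v$ killed by all deletions, and a functional $v^*$ vanishing on the images of all insertions, with $v^*(v)\ne0$.

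We choose both on the highest weight space of $U$. An operation at an interior vertex $a_i$ relates $U$ to a shorter word. That word has a smaller highest weight unless $a_i=n$ and $a_{i-1}\ne a_{i+1}$.

At a vertex of the latter kind, the exponent allows at most one of the two operations. On highest weight spaces it relates a space of dimension $(\dim\Delta')^2$ to a smaller one, by (3.5). So the deletion has a kernel, or the insertion has a cokernel. Distinct vertices of this kind involve disjoint pairs of tensor factors. Taking tensor products of suitable vectors and functionals proves the claim.

*Step 3: cancellation.* We use induction on the maximal length $r$ of a word in the complex, and then on the number of summands of that length.

Suppose that an entry between two copies of a word $U$ of length $r$ is $c+\psi_2\psi_1$, where $c\in\mathbb C^\times$ and $\psi_2\psi_1$ factors through a sum $U'$ of shorter words. Add the contractible complex $U'\xrightarrow{1}U'$. The identity
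$$\begin{pmatrix}c+\psi_2\psi_1&0\\0&1\end{pmatrix}=\begin{pmatrix}1&\psi_2\\0&1\end{pmatrix}\begin{pmatrix}c&-\psi_2\\\psi_1&1\end{pmatrix}\begin{pmatrix}1&0\\-\psi_1&1\end{pmatrix}$$
allows us to cancel the two copies of $U$ by Gaussian elimination. This preserves acyclicity and the Euler characteristic, so induction applies.

Otherwise, let $U$ be a summand of length $r$. By Step 1, every entry leaving $U$ is a combination of composites beginning with a deletion. Every entry arriving at $U$ is a combination of composites ending with an insertion. The vector of Step 2 is then a cocycle and not a coboundary, which is impossible. ∎

Write $g=g_1\cdots g_N$ as a reduced word, with $g_i=T_{a_i}^{\pm1}=1-k_i\mathbb H$. Here $k_i=e_{a_i}$ for a positive letter and $k_i=t_{a_i}^{-1}$ for a negative one. Put $u_i=g_1\cdots g_i$ and $v_i=g_{i+1}\cdots g_N$. Then
$$g=1-D\mathbb H,\qquad D=\sum_iu_{i-1}k_i.$$

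**Corollary 5.2.2.** *If $g\mathcal W\subset\langle\mathcal W\langle-1\rangle,\mathcal W\rangle$, then $D$ is homogeneous of level zero. If $g\mathcal W\subset\mathcal W$, then $g=1$.*

*Proof.* In the first case, Proposition 5.2.1 shows that $D\mathbb A+D\mathbb A'$ has levels $0$ and $1$ only. Since $\mathbb A$ and $\mathbb A'$ are invertible, $D$ has no component of negative or positive level. In the second case we also get $D\mathbb A'=0$. So $D=0$, and $g=1$ by Lemma 5.1.1. ∎

### 5.3 Self-intersections

Give the interior of the $n$-punctured disc a complete hyperbolic metric, with cusps at the punctures and a funnel at the boundary. Join the punctures to the boundary by disjoint geodesic rays $r_1,\dots,r_n$, in cyclic order. Choose two boundary points $*_-,*_+$ between $r_n$ and $r_1$, with $*_-$ next to $r_1$.

Cutting along the rays gives a convex region $\Pi$. Parametrize its boundary from $*_-$ to $*_+$ by $[-\infty,\infty]$, so that the two copies of a point of $r_a$ are $a-\varepsilon$ and $a+\varepsilon$, with $0<\varepsilon<\frac12$. We identify $\mathsf F_n$ with the homotopy classes of arcs from $*_-$ to $*_+$. The letter $T_a$ means leaving $\Pi$ at $a-\varepsilon$ and returning at $a+\varepsilon$.

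**Theorem 5.3.1.** *If $g\mathcal W\subset\langle\mathcal W\langle-1\rangle,\mathcal W\rangle$, then $g$ is represented by a simple arc.*

*Proof.* Let $\gamma$ be the geodesic representing $g$. It crosses the rays according to the reduced word. After a small move of the rays, none of its self-intersections lies on them.

At the $i$th letter, let $\gamma$ leave $\Pi$ at $p_i$ and return at $p_i'$. Put $p_0'=-\infty$ and $p_{N+1}=\infty$. Then $\gamma$ consists of the chords $c_s$ from $p_s'$ to $p_{s+1}$, for $0\le s\le N$. Below, a bracketed inequality equals $1$ if it holds and $0$ otherwise.

Let $\theta$ be the derivation of $\mathcal R$ which multiplies a homogeneous element by its level. We have
$$\theta(g_i)=-k_i\mathbb A'+[p_i>p_i'](1-g_i),\qquad v_i=1-\sum_{j>i}k_j\mathbb Hv_j.$$
By Corollary 5.2.2, $\theta(g)=-D\mathbb A'$. The Leibniz rule now gives
$$0=\sum_{i<j}u_{i-1}(k_i\mathbb A'k_j\mathbb H)v_j+\sum_i[p_i>p_i'](u_{i-1}v_i-g).\tag{5.2}$$

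The middle factor is $0$ if $a_i<a_j$, and $(1-g_i)(1-g_j)$ if $a_i>a_j$. If $a_i=a_j$, it is $-g_i(1-g_j)$ for $g_i$ positive and $1-g_j$ for $g_i$ negative; here we use $T_ae_a=-t_a$. In every case,
$$k_i\mathbb A'k_j\mathbb H=[p_i'>p_j]g_ig_j-[p_i>p_j]g_j-[p_i'>p_j']g_i+[p_i>p_j'].$$
Substituting into (5.2), we obtain
$$0=\rho g+\sum_{0\le s<t\le N}\ell_{st}\,u_sv_t,\tag{5.3}$$
where $\rho\in\mathbb Z$ and
$$\ell_{st}=[p_s'>p_{t+1}]-[p_{s+1}>p_{t+1}]-[p_s'>p_t']+[p_{s+1}>p_t'].$$
This number is $\pm1$ if $c_s$ and $c_t$ cross, and $0$ otherwise.

Let $\tilde\gamma$ be the lift of $\gamma$ through the distinct tiles $u_0\Pi,\dots,u_N\Pi$. A crossing of $c_s$ and $c_t$ gives a common point of $\tilde\gamma$ and $u_su_t^{-1}\tilde\gamma$ in the tile $u_s\Pi$. Two distinct geodesics meet at most once. So, among crossing pairs, the element $u_su_t^{-1}\ne1$ determines $s$, and then $t$.

The elements $u_sv_t=u_su_t^{-1}g$ occurring in (5.3) are therefore distinct from each other and from $g$. By Lemma 5.1.1, there are no crossings. ∎

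## 6. Semiorthogonal Decompositions of the Quadric

### 6.1 Full Exceptional Collections

If $E$ is a shift of $gP_a$, put $T_E=gT_ag^{-1}\in\mathsf F_n$. This is well defined. Indeed, if $gP_a$ and $g'P_b$ agree up to shift, then $\operatorname{HOM}(gP_a,g'P_b)$ is two-dimensional, hence a trivial representation. Lemma 5.1.2 forces $a=b$ and $g^{-1}g'\in\langle T_a\rangle$.

Conversely, $T_E$ determines $E$ up to shift, because the centralizer of $T_a$ is $\langle T_a\rangle$. By Theorem 4.3.2, $T_E$ is defined for every spherical object. It acts as the cone of evaluation from the objects $E\langle j\rangle$.

**Lemma 6.1.1.** *Extend a full exceptional collection $(E_1,\dots,E_n)$ of $\mathcal W$ by $E_{i+n}=E_i\langle1\rangle$. For every $i\in\mathbb Z$,*
$$T_{E_i}\langle E_{i+1},\dots,E_{i+n}\rangle=\langle E_i,\dots,E_{i+n-1}\rangle.$$

*Proof.* By (3.6), $\operatorname{Hom}^*(E_i,E_j)=0$ unless $i\le j\le i+n$. Hence $T_{E_i}E_j=L_{E_i}E_j$ for $i<j<i+n$, and $T_{E_i}E_{i+n}=E_i[1]$. ∎

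**Theorem 6.1.2.** *The braid group acts simply transitively on the full exceptional collections in $D^b(Q)$, taken up to shifts of their members.*

*Proof.* A full exceptional collection has length $n=\operatorname{rank}K_0(Q)$. By Lemma 6.1.1, both $T_{E_1}\cdots T_{E_n}$ and $T_1\cdots T_n$ carry $\mathcal W$ onto $\mathcal W\langle-1\rangle$. They are equal by Corollary 5.2.2.

Thus $(E_i)\mapsto(T_{E_i})$ maps collections up to shifts injectively to the tuples in Theorem 2.1.1. Since $T_{L_EF}=T_ET_FT_E^{-1}$, it intertwines mutations with the Hurwitz action. The result follows from Theorem 2.1.1. ∎

### 6.2 Admissible Subcategories

Let $\mathcal B\subset\mathcal W$ be admissible. Since $\mathcal W$ is generated by an exceptional collection, each $\mathcal B\langle j\rangle$ is admissible in $\mathcal D$. Let $\rho_j$ be the right adjoint of its inclusion, and define
$$\rho X=\bigoplus_j\rho_jX,\qquad\widetilde X=\operatorname{Cone}(\rho X\to X).$$
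For $X\in\mathcal W$, only $j=-1,0$ contribute. Represent $\rho_jP_a\to P_a$ as the inclusion of a termwise split subcomplex in a model of $P_a$. Lemma 3.3.1 makes this map equivariant. Hence $\widetilde P_a$ is equivariant.

**Lemma 6.2.1.** *As graded representations of $G$,*
$$\operatorname{Hom}^*(\widetilde P_a,\widetilde P_b\langle i\rangle)\cong\operatorname{Hom}^*(P_a,P_b\langle i\rangle).$$

*Proof.* Put $X=P_a$ and $Y=P_b\langle i\rangle$. The defining triangles give a commutative square
$$\begin{array}{ccc}\operatorname{Hom}^*(X,\widetilde Y)&\xrightarrow{\ \alpha\ }&\operatorname{Hom}^*(X,\rho Y[1])\\ {\scriptstyle\beta}\downarrow&&\downarrow\\ \operatorname{Hom}^*(\rho X,\widetilde Y)&\longrightarrow&U_0\oplus U_1,\end{array}$$
where $U_k=\bigoplus_j\operatorname{Hom}^*(\rho_jX,\rho_{j+k}Y[1])$.

By adjunction, $U_0$ maps isomorphically onto $\operatorname{Hom}^*(\rho X,Y[1])$. The bottom arrow followed by projection to $U_1$ is therefore an isomorphism.

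The cone of $\rho_jX\to X$ lies in $\mathcal B\langle j\rangle^\perp$, which equals ${}^\perp(\mathcal B\langle j+1\rangle)$ by (3.6). So the right arrow followed by projection to $U_1$ is also an isomorphism.

Thus $\alpha$ and $\beta$ have isomorphic kernels and cokernels. The third terms of their long exact sequences are $\operatorname{Hom}^*(X,Y)$ and $\operatorname{Hom}^*(\widetilde X,\widetilde Y)$. These are isomorphic by complete reducibility. ∎

**Lemma 6.2.2.** *There is $g\in\mathsf F_n$ with $\langle\widetilde P_1,\dots,\widetilde P_n\rangle=g\mathcal W$.*

*Proof.* The objects $\widetilde P_a$ are spherical by Lemma 6.2.1. By Theorem 4.3.2, we may apply one element of $\mathsf F_n$ to all of them so that $\widetilde P_n$ is a shift of some $P_c$.

For $a\le d$, the highest weight of $\operatorname{HOM}(\widetilde P_n,\widetilde P_a)$ is $1$. By Theorem 4.3.2 and Lemma 5.1.2, $\widetilde P_a$ is a shift of $T_c^jP_b$, where exactly one of $b,c$ equals $n$.

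Suppose that $c\le d$. Then $\operatorname{HOM}(\widetilde P_1,\widetilde P_2)$ is a shift of some $\operatorname{HOM}(P_n,T_c^jP_n)$. By (5.1), the coefficient of $\zeta^2$ in its Euler character is divisible by $(\dim\Delta')^2\geq4$. But this representation is $V$, and $\dim V\{2\}=1$. Hence $c=n$.

Up to cohomological shifts, we now have $\widetilde P_n=S_f$ and $\widetilde P_a=L(c_a,f_a)$. Since $\operatorname{Hom}^*(\widetilde P_a,\widetilde P_n)\ne0$, (3.3) gives $f_a=f$. Then (3.2) gives $A_{c_{a+1}-c_a}\cong V$, so $c_{a+1}=c_a+1$. Our category is therefore
$$\langle L(k+1,f),\dots,L(k+d,f),S_f\rangle$$
for some $k$.

Write $k=a+dj$ with $0\le a<d$, and apply a power of $T_n$ to make $f=-j$. By (3.4), the category is then generated by the $n$ consecutive objects
$$P_{a+1}\langle j\rangle,\dots,P_n\langle j\rangle,\ P_1\langle j+1\rangle,\dots,P_a\langle j+1\rangle.$$
It lies in the orbit of $\mathcal W$ by Lemma 6.1.1. ∎

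**Theorem 6.2.3.** *The map $g\mapsto\mathcal W\cap{}^\perp(g\mathcal W)$ is a bijection from the classes of simple arcs to the admissible subcategories of $D^b(Q)$. Each such subcategory is generated by part of a full exceptional collection.*

*Proof.* A simple arc cuts the disc in two. By the classification of surfaces, it is the image under a mapping class of one of the arcs $T_{k+1}\cdots T_n$, with $0\le k\le n$. So its class is $g=T_{E_{k+1}}\cdots T_{E_n}$ for a mutation $(E_i)$ of $(P_i)$. Lemma 6.1.1 gives
$$g\mathcal W=\langle E_{k+1}\langle-1\rangle,\dots,E_n\langle-1\rangle,E_1,\dots,E_k\rangle.$$
Hence $\mathcal W\cap{}^\perp(g\mathcal W)=\langle E_{k+1},\dots,E_n\rangle$. This admissible subcategory determines $g\mathcal W$ by the last display, and so determines $g$ by Corollary 5.2.2.

For surjectivity, let $\mathcal B$ be admissible and take $g$ from Lemma 6.2.2. The objects $\widetilde P_a$ lie in $\langle\mathcal W\langle-1\rangle,\mathcal W\rangle$, so $g$ is simple by Theorem 5.3.1. For $X\in\mathcal W$, we have
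$$\operatorname{Hom}^*(X,\widetilde P_a)=\operatorname{Hom}^*\big(X,\operatorname{Cone}(\rho_0P_a\to P_a)\big).$$
These cones generate the right orthogonal of $\mathcal B$ in $\mathcal W$. Thus $\mathcal W\cap{}^\perp(g\mathcal W)=\mathcal B$. ∎

**Corollary 6.2.4.** *Every semiorthogonal decomposition of $D^b(Q)$ is obtained by grouping consecutive members of a mutation of Kapranov's collection. There are no phantoms. Every exceptional collection extends to a full one, and every exceptional object is a shifted vector bundle.*

*Proof.* Each component is generated by an exceptional collection, by Theorem 6.2.3. Concatenating these collections and applying Theorem 6.1.2 gives the first assertion. A nonzero admissible subcategory thus has a Grothendieck group of positive rank. Applying Theorem 6.2.3 to the orthogonal of an exceptional collection extends it to a full one.

Mutations of a full exceptional collection of $\dim Q+1$ sheaves consist of shifted sheaves [Bo1, §9]. An exceptional sheaf on $Q$ is $G$-equivariant [Po2], and hence locally free. ∎

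### 6.3 Gram Matrices in Bondal's Groupoid

Let $z_1^{\pm1},\dots,z_{n/2}^{\pm1},1$ be the characters of a maximal torus of $G$ on $V$. All representations of $G$ are self-dual, so the equivariant Euler form is bilinear. Each full exceptional collection therefore defines a family $\mathbb A(z)\in\mathcal A_n$, invariant under the Weyl group of type $B_{n/2}$.

By localization at the torus fixed points, the Serre operator has eigenvalues $-z_i^{\pm d}$. Hence
$$\det\big(\mathbb A(z)+\lambda\mathbb A(z)^T\big)=\prod_{i=1}^{n/2}(\lambda-z_i^d)(\lambda-z_i^{-d}).$$
In the notation of [Ch, (6.10)], the Casimirs are $\mathcal K_i=z_i^d$, up to the Weyl group. Theorem 6.1.2 identifies all the families that arise.

**Corollary 6.3.1.** *The equivariant Gram matrices of full exceptional collections on $Q$ form one orbit under mutations and sign changes. It is the orbit of the matrix with entries*
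$$\mathbb A_{ab}=\operatorname{ch}\Big(\textstyle\bigwedge^{b-a}V\oplus\bigwedge^{b-a-2}V\oplus\cdots\Big),\qquad\mathbb A_{an}=\operatorname{ch}\Delta\qquad(a\le b\le d).$$

## 7. Conclusion

We classified the exceptional collections and the admissible subcategories on all odd-dimensional complex quadrics. Equivariance reduced spherical objects to standard ones, and the noncommutative Gram matrix singled out the simple arcs. The following questions remain.

1. *Even quadrics.* Our argument does not cover them. Proposition 4.2.1 uses an element of $\mathrm{Spin}(V)$ that exchanges $\xi$ and $\eta$ and is scalar on $V'$. No such element exists when $d$ is even.

2. *Other varieties with $\dim+1$ exceptional bundles.* The admissible subcategories of $V_5$, $V_{22}$ and the adjoint fivefold of $G_2$ would require a substitute for Section 4.

3. *Cluster coordinates.* It would be interesting to lift the families of Corollary 6.3.1 explicitly to the cluster variety of [CS, Ch], compatibly with the birational Weyl group action.
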